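# Regular curves and regular divisors on arithmetic schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kerz's conjecture on space-filling curves: on a regular quasi-projective arithmetic scheme, every finite set of closed points lies on a regular horizontal curve. We also prove that regular hypersurface sections exist on all regular arithmetic surfaces and on regular affine schemes of finite type over $\mathbb Z$ of any dimension. Finally, we prove the Bertini theorem for normality over $\mathbb Z$. The results are unconditional and do not extend the base ring.

## 1. Introduction

Kerz [Ke, Conjecture 2.1] conjectured that every finite set of closed points of a regular quasi-projective arithmetic scheme lies on a regular curve, closed in the scheme. Over finite fields, such curves come from the Bertini theorems of Gabber and Poonen. Over $\mathbb Z$, one must exclude singular points above infinitely many primes at once. This leads to squarefree values of discriminants of very large degree, whereas the squarefree-values conjecture in one variable has only recently been proved in degree four [OA].

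To my knowledge, the best previous results are the following.

- The approximation lemma of higher class field theory gives a curve that is regular *at the given points* [Ke, §2].
- Poonen [Po, Theorem 5.1] proved a Bertini regularity theorem over $\mathbb Z$, with a density, assuming the $abc$ conjecture and an auxiliary conjecture.
- Bhargava, Shankar and Wang [BSW] proved it unconditionally for $\mathbb P^1_{\mathbb Z}$.
- X. Wang [Wa] obtained sections of degree $d$ of a regular projective arithmetic variety that are regular above all primes $p\le e^{\varepsilon d}$.
- Autissier [Au] obtained good sections after a finite extension of the base. Charles [Ch] obtained irreducible sections.
- Ghosh and Krishna [GK] proved Bertini theorems for regularity and normality over any discrete valuation ring.

Throughout, subschemes are locally closed, and $H_f\subset\mathbb P^n_{\mathbb Z}$ is the hypersurface defined by a form $f\in\mathbb Z[T_0,\dots,T_n]$.

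**Theorem A (Kerz's conjecture).** *Let $X\subset\mathbb P^n_{\mathbb Z}$ be a regular integral subscheme, flat over $\mathbb Z$, of dimension $m\ge2$. Let $S$ be a finite set of closed points of $X$. Then there are forms $f_1,\dots,f_{m-1}$ such that*
$$C=X\cap H_{f_1}\cap\dots\cap H_{f_{m-1}}$$
*is a regular integral curve, flat over $\mathbb Z$, containing $S$. Given a finite surjective morphism $Y\to X_{\mathbb Q}$ with $Y$ irreducible, we can also make $Y\times_XC$ irreducible.*

If $X$ is projective, $C$ is thus the spectrum of the ring of integers of a number field. By the last assertion, a given connected finite étale cover of $X$ can be kept connected over $C$.

A *Taylor condition* on $X$ is a pair $(Z,\phi)$, where $Z\subset X$ is a closed subscheme that is the spectrum of a finite ring, and $\phi\in\mathcal O(Z)$. For a form $f$ of degree $d$, define $f|_Z$ on each connected component of $Z$ to be $f/T_j^d$, where $j$ is the least index with $T_j$ invertible there.

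**Theorem B.** *Let $X\subset\mathbb P^n_{\mathbb Z}$ be a subscheme with a Taylor condition $(Z,\phi)$. Assume that either*

*(a) all fibres of $X\to\operatorname{Spec}\mathbb Z$ have dimension at most one, or*

*(b) $X\subset\mathbb A^n_{\mathbb Z}=\{T_0\ne0\}$.*

*Then there is a form $f$ with $f|_Z=\phi$ such that $f\notin\mathfrak m_{X,\xi}^2$ for every closed point $\xi\in X\setminus Z$. In case (b), if $X_{\mathbb Q}$ is geometrically irreducible of dimension at least two, we can make $X_{\mathbb Q}\cap H_f$ geometrically irreducible.*

For $X$ regular and flat over $\mathbb Z$, this gives a regular divisor through any finite set of closed points. No condition is imposed on the singularities of the fibres.

**Theorem C.** *Let $X\subset\mathbb P^n_{\mathbb Z}$ be a normal integral subscheme, flat over $\mathbb Z$, of dimension at least two. Every finite set of regular closed points of $X$ lies on a divisor $X\cap H_f$ that is normal, integral and flat over $\mathbb Z$.*

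I do not prove Poonen's density formula. Nor do I prove the existence of regular *divisors* on projective schemes of dimension at least three.

**Method.** The starting point is the idea of [GK] that the condition $f\notin\mathfrak m^2$ can be imposed on smooth strata of an arbitrary fibre and then lifted to the total space. We make this uniform in the prime and obtain a pencil $(x:y)$ that behaves well on every fibre. We then take $f=G(x,y)$, where $G$ is a binary form of large degree. At large primes, regularity depends only on $\operatorname{disc}G$ and on the values of $G$ at finitely many fixed algebraic points. Both can be sieved unconditionally, the first by [BSW]. Choosing a family whose discriminant factors is in the spirit of Kedlaya [Ked].

## 2. Tools

All schemes over $\mathbb Z$ under discussion are of finite type. Their closed points are the points with finite residue field, and their regular loci are open. Regularity can be checked at closed points. An irreducible such scheme is catenary and has the same dimension at all closed points. We write $X_p$ for the fibre above $p$.

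### 2.1. Good sections

Call a section $f$ of a line bundle *good on $X$ at a closed point $\xi$* if $f\notin\mathfrak m_{X,\xi}^2$ in a local trivialization. If $X$ is regular at $\xi$, this means that the zero scheme of $f$ either misses $\xi$ or is a regular divisor there. We use the following fact repeatedly.

**(G)** *Let $U\to X$ send the closed point $\upsilon$ to $\xi$. If the pullback of $f$ is good at $\upsilon$, then $f$ is good at $\xi$. The converse holds if $U\to X$ is smooth.*

The first assertion is immediate. For the second, a smooth morphism induces an injection $\mathfrak m_\xi/\mathfrak m_\xi^2\to\mathfrak m_\upsilon/\mathfrak m_\upsilon^2$.

A *stratum* is an integral scheme that is smooth over $\mathbb Z$ or over some $\mathbb F_p$. A *stratification* of $X$ is a finite family of subschemes that are strata and cover $X$. They need not be disjoint. Stratifications exist by Noetherian induction.

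A *critical point* of a function on a smooth variety is a zero of its differential. On a zero-dimensional variety every point is critical.

We use two results of Ghosh and Krishna.

**(GK1)** [GK, Corollary 4.10] *Let $W\subset\mathbb P^n_{\mathbb F_p}$ be any subscheme, $Z\subset\mathbb P^n_{\mathbb F_p}$ a finite subscheme, and $\phi\in\mathcal O(Z)$. Consider the forms of degree $d$ that satisfy $f|_Z=\phi$ and are good on $W$ outside $Z$. Their proportion is bounded below by a positive constant for large $d$.*

**(GK2)** [GK, Corollary 3.2] *If $X$ is normal, integral, separated and of finite type over $\mathbb Z$, then only finitely many points $\xi\in X$ have $\dim\mathcal O_{X,\xi}\ge3$ and $\operatorname{depth}\mathcal O_{X,\xi}=2$.*

### 2.2. Sieves

Densities in $\mathbb Z^\rho$ are taken with respect to the boxes $[-B,B]^\rho$, as $B\to\infty$. For each prime $p$, let $E_p\subset\mathbb Z^\rho$ be a union of congruence classes modulo a power of $p$. We say that $(E_p)$ *has small tail* if the upper density $\varepsilon(M)$ of $\bigcup_{p>M}E_p$ tends to $0$ as $M\to\infty$.

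This property is preserved by finite unions and by translation by a fixed vector. It implies that the density $\beta_p$ of $E_p$ tends to $0$.

**Lemma 1** (cf. [PS, Lemma 20]). *If $(E_p)$ has small tail and $E_p\neq\mathbb Z^\rho$ for all $p$, then the complement of $\bigcup_pE_p$ has positive lower density.*

*Proof.* The Chinese remainder theorem gives $\prod_{p>M}(1-\beta_p)\ge1-\varepsilon(M)$. Hence $\prod_p(1-\beta_p)>0$. The lower density in question is at least $\prod_{p\le M}(1-\beta_p)-\varepsilon(M)$. Let $M\to\infty$. ∎

Let $\mathcal V_k\cong\mathbb Z^{k+1}$ be the lattice of binary forms of degree $k$.

**Lemma 2.** *The following families have small tail.*

1. *The points of $\mathbb Z^\rho$ that reduce modulo $p$ into a fixed closed subscheme of $\mathbb A^\rho_{\mathbb Z}$ whose generic fibre has codimension at least two.*
2. *The forms $G\in\mathcal V_k$ with $p^2\mid\operatorname{disc}G$, where $k\ge3$.*
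3. *The forms $G\in\mathcal V_k$ with $G(\alpha,\beta)\in\mathfrak p^2$ for some prime $\mathfrak p\mid p$ of $\mathcal O_L$. Here $(\alpha:\beta)$ is a closed point of $\mathbb P^1_{\mathbb Q}$ with residue field $L$, we have $\alpha,\beta\in\mathcal O_L$, and $k\ge[L:\mathbb Q]$.*

*Proof.* (1) This is Ekedahl's sieve [Ek]; see also [PS, Lemma 21].

(2) This is the tail estimate of Bhargava, Shankar and Wang. By [BSW, Theorem 5] with $M=B^{1/2}$, only $o(B^{k+1})$ forms of height at most $B$ have $p^2\mid\operatorname{disc}G$ for some $p>B^{1/2}$. The local density is $O(p^{-2})$ [BSW, Proposition A.1]. Counting residue classes modulo $p^2$ therefore bounds the contribution of $M<p\le B^{1/2}$ by $O(B^{k+1}/M)$.

(3) Put $\nu=[L:\mathbb Q]$, and let $\|\gamma\|$ be the largest absolute value of a conjugate of $\gamma\in L$. Distinct elements of an ideal $\mathfrak a$ are at distance at least $(N\mathfrak a)^{1/\nu}$. By packing balls in $L\otimes\mathbb R$, the number of *nonzero* $\gamma\in\mathfrak a$ with $\|\gamma\|\le R$ is at most $(3R)^\nu/N\mathfrak a$.

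The linear map $G\mapsto G(\alpha,\beta)$ has rank $\nu$. On forms of height at most $B$, its values have size $O(B)$ and its fibres have $O(B^{k+1-\nu})$ elements. Summing over $\mathfrak a=\mathfrak p^2$ with $p>M$ gives $O(B^{k+1}/M)$ forms. The kernel contributes $O(B^k)$. ∎

If $k\ge 3$ and $p^2\nmid\operatorname{disc}G$, then $G$ is good on $\mathbb P^1_{\mathbb Z}$ at all points above $p$. Indeed, $G$ is nonzero modulo $p$, and its zero scheme over $\mathbb Z_{(p)}$ is the spectrum of an order of discriminant $\operatorname{disc}G$. That order is maximal, hence regular.

### 2.3. Irreducibility

We use two classical facts.

**(I1)** *Let $Y$ be an irreducible, respectively geometrically irreducible, scheme of finite type over $\mathbb Q$. Let $Y\to\mathbb P^N$ have image of dimension at least two. Then the preimage of a general rational hyperplane is irreducible, respectively geometrically irreducible.*

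This is [Jo, Théorème 6.3], applied to the geometric components of $Y$, which are Galois conjugate.

**(I2)** *Let $Y$ be an irreducible curve over $\mathbb Q$ with a nonconstant map to $\mathbb P^1$. For $k\geq1$, the preimage of $\{G=0\}$ is irreducible for a density-one set of $G\in\mathcal V_k$.*

Indeed, the incidence variety is a vector bundle over $Y_{\rm red}$. It is thus irreducible, and it is dominant and generically finite over $\mathbb A^{k+1}$. Apply Hilbert's irreducibility theorem and the fact that thin sets have density zero [Se, Chapters 9 and 13].

## 3. A bound uniform in the characteristic

**Lemma 3.** *Let $U\subset\mathbb A^n_{\mathbb Z}$ be a stratum. There is $d_0$ with the following property. Let $d\ge d_0$, let $\mathbb F_q$ be any finite field, and let $h_0\in\mathbb F_q[x_1,\dots,x_n]$ have degree at most $d$. Among the polynomials*
$$g\in h_0+\mathbb F_q[x_1,\dots,x_n]_{\le d-1},$$
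*the proportion whose critical locus on $U_{\mathbb F_q}$ has positive dimension is at most $q^{-d/3}$.*

*Proof.* We may assume that $U_{\mathbb F_q}$ has pure dimension $\ell\ge1$. A critical locus of positive dimension dominates $\mathbb A^1$ under some coordinate $x_i$. Fix $i$; we bound the probability of this event.

As in Poonen's decoupling argument [Po, §2], we add a structured random term. Write
$$g=h+\sum_{j=1}^n g_j(x_i)\,x_j,\qquad \deg g_j\le d-2 .$$
Adding such a sum preserves the given coset. So it suffices to bound the probability for fixed $h$ of degree at most $d$ and independent, uniformly random $g_1,\dots,g_n$.

Let $\kappa=\mathbb F_q(s)$ with $s$ transcendental. If the event occurs, $g$ has a critical point $u\in U(\bar\kappa)$ with $x_i(u)=s$. Let $I\subset\mathbb A^{3n}_{\bar\kappa}$ be the set of triples $(u,a,b)$ with $u\in U(\bar\kappa)$, $x_i(u)=s$, and
$$dh+\sum_j a_j\,dx_j+\Big(\sum_j b_jx_j(u)\Big)dx_i=0\quad\text{on }T_uU. \tag{3.1}$$
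The event implies that $(a,b)=\big((g_j(s))_j,(g_j'(s))_j\big)$ lies in the projection of $I$ to $\mathbb A^{2n}$.

The possible points $u$ form a set of dimension at most $\ell-1$. For fixed $(u,b)$, equation (3.1) imposes $\ell$ independent affine-linear conditions on $a$. Hence $\dim I\le2n-1$.

Choose equations for the closure of $U$. Choose also finitely many vector fields with coefficients in $\mathbb Z[x_1,\dots,x_n]$ that generate the relative tangent bundle of $U$. These exhibit $I$ as an open subset of an algebraic set cut out by equations of degree at most $d+c$, where $c$ depends only on $U$. By Bézout's inequality [He], the degrees of the components of that set sum to at most $(d+c)^{3n}$.

Linear projection does not increase degree. So a nonzero polynomial $D(a,b)$ over $\bar\kappa$, of degree at most $(d+c)^{3n}$, vanishes on the projection of $I$. Expand $D$ in a $\kappa$-basis of $\bar\kappa$, take a nonzero component, and rescale it. We obtain a polynomial $D_1\in\mathbb F_q[s][a,b]$ whose coefficients have no common factor, and the event implies
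$$D_1\big((g_j(s))_j,(g_j'(s))_j\big)=0 .$$

Put $e=\lfloor(d-1)/2\rfloor$ and specialize $s$ to an element $\sigma$ of degree $e$ over $\mathbb F_q$. The specialization of $D_1$ is nonzero. The map $g_j\mapsto(g_j(\sigma),g_j'(\sigma))\in\mathbb F_{q^e}^2$ is injective on polynomials of degree less than $2e$, so it is surjective. Thus the $2n$ arguments of $D_1$ are independent and uniform in $\mathbb F_{q^e}$.

By the Schwartz–Zippel bound, the event has probability at most $(d+c)^{3n}q^{-e}$. Finally, $n(d+c)^{3n}q^{-e}\le q^{-d/3}$ for all $q\ge2$ once $d$ is large. ∎

Averaging over $h_0$ gives the same bound for the space of all polynomials of degree at most $d$.

## 4. Sections that behave well on every fibre

Fix a subscheme $X\subset\mathbb P^n_{\mathbb Z}$, a stratification of $X$, and a Taylor condition $(Z,\phi)$. Let $\Sigma$ be the set of primes below $Z$. Let $\mathcal F_d$ be the lattice of forms of degree $d$. Consider these conditions on $f\in\mathcal F_d$:

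- **(T)** We have $f|_Z=\phi$, and for each $p\in\Sigma$ the form $f$ is good on $X_p$ outside $Z$.
- **(C$_i$)** For every stratum $U$ and every prime $p$, the function $f/T_i^d$ has finitely many critical points on $U_p\cap\{T_i\ne0\}$.

**Proposition 4.**

*(a) For large $d$, a set of $f\in\mathcal F_d$ of positive lower density satisfies (T) and all the (C$_i$), and is good on $X$ at all but finitely many closed points.*

*(b) Let $V\subset\{T_0=0\}$ be a closed subscheme that is finite over $\mathbb Z$ and disjoint from $Z$. Then some form of positive degree satisfies (T) and (C$_0$) and has no zero on $V$.*

*Proof.* We prove both parts together, taking $V=\emptyset$ in (a).

The Picard group of a finite $\mathbb Z$-scheme is torsion (see [GLL], where this is used for Noether normalization). So $\mathcal O_V(e)$ has a generator $\epsilon$ for some $e\ge1$. After replacing $\epsilon$ by a power, we have $\epsilon|_{V_p}=1$ for all $p\in\Sigma$, in the convention of §1. In (a), take $e=1$. Let $d$ be a large multiple of $e$.

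*The primes in $\Sigma$.* By (GK1) and Lemma 3, for each $p\in\Sigma$ there is a form $\bar f_p$ of degree $d$ over $\mathbb F_p$ with three properties:

- it restricts to $\phi$ on $Z_p$ and to $1$ on $V_p$;
- it is good on $X_p$ outside $Z$;
- it satisfies all the (C$_i$) at $p$.

Put $N=\prod_{p\in\Sigma}p$ and choose a common lift $f_0\in\mathcal F_d$. On the affine scheme $Z\sqcup V$, the restriction of $f_0$ agrees modulo $N$ with the section prescribed by $\phi$ and $\epsilon^{d/e}$. By Serre vanishing, $\mathcal F_d\to H^0(Z\sqcup V,\mathcal O(d))$ is surjective. We may therefore change $f_0$ by an element of $N\mathcal F_d$ so that $f_0|_Z=\phi$ and $f_0$ restricts to $\epsilon^{d/e}$ on $V$.

Choose $A\ge1$ with $N^A\mathcal O(Z)=0$. Consider the families
$$f=f_0+N^Ah,\quad h\in\mathcal F_d\qquad\text{in case (a)},$$
$$f=f_0+N^AT_0h,\quad h\in\mathcal F_{d-1}\qquad\text{in case (b)}.$$
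Every member satisfies (T), has no zero on $V$, and satisfies the (C$_i$) at the primes of $\Sigma$.

*The other primes.* Let $\mathbb A^\rho$ be the space of coefficients of $h$, over $\mathbb Z[1/N]$. Let $\mathcal B\subset\mathbb A^\rho$ be the locus where one of the relevant critical loci has positive dimension. Here all $i$ are relevant in (a), and only $i=0$ in (b). The set $\mathcal B$ is constructible. For large $d$, Lemma 3 gives
$$\#\mathcal B(\mathbb F_q)\le q^{\rho-2}$$
for every $q$ prime to $N$.

If $\mathcal B_{\mathbb Q}$ had codimension at most one, so would $\mathcal B_p$ for large $p$. The Lang–Weil estimate would then contradict this bound. Hence $\mathcal B_{\mathbb Q}$ has codimension at least two. Away from finitely many primes, $\mathcal B$ lies in the closure of $\mathcal B_{\mathbb Q}$. By Lemmas 1 and 2(1), a set of $h$ of positive lower density avoids $\mathcal B$ modulo every $p\nmid N$. This proves (b), and all of (a) except its last clause.

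For that clause, discard a proper Zariski closed set of forms. By Bertini's theorem in characteristic zero, we may then assume that $H_f$ is transverse to every $U_{\mathbb Q}$. The locus on $U$ where $f$ and its relative differential both vanish now lies above finitely many primes. It is finite above each of them, by the (C$_i$). At all other closed points, $f$ is good by (G). ∎

A form satisfying all the (C$_i$) cannot vanish identically on a positive-dimensional component of any $U_p$. Therefore
$$\dim(X\cap H_f)_p\le\max(\dim X_p-1,\,0)\quad\text{for all }p. \tag{4.1}$$

## 5. Binary forms in a pencil

Keep the notation of §4.

**Proposition 5.** *Assume that $T_0$ is invertible on $Z$. Let $x=T_0^d$, and let $y\in\mathcal F_d$ satisfy (T) and (C$_0$). Assume that $x$ and $y$ have no common zero on $X$.*

*Let $k$ be sufficiently large, let $r\ge0$, and let $M$ be sufficiently large in terms of $k$ and $r$. Then, for any $G_1,\dots,G_r\in\mathcal V_k$, a set of $G\in\mathcal V_k$ of positive lower density has the following properties.*

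1. *$G$ is primitive and $G(x,y)|_Z=\phi$.*
2. *$G(x,y)$ is good on $X$ outside $Z$.*
3. *For $p\le M$, the form $G(x,y)$ is good on $X_p$ outside $Z$.*
4. *For $p>M$ and $1\le i\le r$, we have $p^2\nmid\operatorname{disc}(G+G_i)$.*

*Proof.* Write $t=y/x$ and $g(t)=G(1,t)$. The relative critical loci of $t$ on the strata are of finite type over $\mathbb Z$ and have finite fibres. So there is $\delta\ge1$, independent of $p$, that bounds the degree over $\mathbb F_p$ of each of their closed points.

*Step 1. For large $k$ and every prime $p$, there is a congruence class of $G$ modulo a power of $p$ on which (1) and (3) hold at $p$.*

Suppose first that $p\notin\Sigma$. Require $g$ modulo $p$ to be a fixed monic irreducible polynomial of degree $k>\delta$. Let $\xi\in X_p$ be a closed point where $G(x,y)$ vanishes. Then $x(\xi)\ne0$, because $G(0,1)\equiv1$ and $x,y$ have no common zero.

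The element $t(\xi)$ has degree $k$ over $\mathbb F_p$. Hence $\xi$ is not a critical point of $t$ on $U_p$, for any stratum $U$ containing it. Since $g$ is separable modulo $p$, the differential $g'(t)\,dt$ is nonzero at $\xi$. So $g(t)$ is good on $U_p$ at $\xi$, and therefore on $X_p$.

Now let $p\in\Sigma$. Choose a monic $\lambda\in\mathbb Z[t]$ with $\lambda(\phi)=0$. By the prime number theorem for progressions in $\mathbb F_p[t]$ [Ro, Theorem 4.8], for all large $k$ there is a monic $h\in1+\lambda\mathbb Z[t]$ of degree $k-1>\delta$ that is irreducible modulo $p$. Require
$$g\equiv t\,h(t)\pmod{p^A},$$
where $p^A$ kills the $p$-primary part of $\mathcal O(Z)$. Then $g(\phi)=\phi$ on that part.

At a zero of $h(t)$ on $X_p$, the previous argument applies. At a zero of $t$ on $X_p\setminus Z$, the function $g(t)$ is a unit times $t$, and so is good by (T). Since $\Sigma$ is finite, one lower bound on $k$ serves all primes.

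*Step 2. A criterion at large primes.*

Let $\pi=(x:y):X\to\mathbb P^1_{\mathbb Z}$. By generic smoothness and Noetherian induction, $X_{\mathbb Q}$ is a finite union of subschemes, each smooth via $\pi$ either over $\mathbb P^1_{\mathbb Q}$ or over a closed point of $\mathbb P^1_{\mathbb Q}$. Let $(\alpha_j:\beta_j)$ be the finitely many closed points that occur. Let $L_j$ be their residue fields, and take $\alpha_j,\beta_j\in\mathcal O_{L_j}$.

Spread this out over $\mathbb Z[1/N_1]$, with $N_1$ so divisible that each pair $\alpha_j,\beta_j$ generates the unit ideal of $\mathcal O_{L_j}[1/N_1]$. Then $X[1/N_1]$ is a finite union of subschemes, each smooth over $\mathbb P^1_{\mathbb Z}$ or over some $\operatorname{Spec}\mathcal O_{L_j}[1/N_1]$, compatibly with $\pi$. By (G), the form $G(x,y)$ is good on $X$ at all points above $p\nmid N_1$, provided that
$$p^2\nmid\operatorname{disc}G,\qquad G(\alpha_j,\beta_j)\notin\mathfrak p^2\quad\text{for all }j\text{ and all }\mathfrak p\mid p. \tag{5.1}$$

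*Step 3. The sieve.*

The fields $L_j$ do not depend on $k$. We may therefore assume that $k\ge3$ and $k\ge[L_j:\mathbb Q]$ for all $j$.

Let $E_p$ be the set of $G$ that violate (5.1) or have $p^2\mid\operatorname{disc}(G+G_i)$ for some $i$. By Lemma 2, the family $(E_p)$ has small tail. Translation preserves local densities, so the density of $E_p$ tends to zero uniformly in $G_1,\dots,G_r$.

Choose $M$ larger than $N_1$ and than all primes in $\Sigma$, and so large that $E_p\neq\mathcal V_k$ for $p>M$. For $p\le M$, redefine $E_p$ to be the complement of the class from Step 1. Lemma 1 now gives the result. ∎

## 6. Proof of Theorem B

### Case (a)

Replace $X$ by its scheme-theoretic closure. Its fibres still have dimension at most one. Apply Proposition 4(a) with the Taylor condition $(Z,1)$ to get a form $x_0$. By (4.1), the projective scheme $V=X\cap H_{x_0}$ is finite over $\mathbb Z$. It is disjoint from $Z$.

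Re-embed $\mathbb P^n$ using $x_0$ as the first coordinate, followed by all monomials of degree $\deg x_0$. Forms in the new coordinates are forms in the old ones. Since $x_0|_Z=1$, the meaning of $f|_Z$ is unchanged. So we may assume that $x_0=T_0$.

Proposition 4(b) gives a form $y$, of some degree $d$, that satisfies (T) and (C$_0$) and has no common zero with $x=T_0^d$ on $X$. Proposition 5 with $r=0$ then gives the required form $f=G(x,y)$. ∎

**Supplement.** *In case (a), we can also make $X\cap H_f$ quasi-finite over $\mathbb Z$. Given an irreducible curve $Y$ over $\mathbb Q$ and a nonconstant morphism $Y\to X_{\mathbb Q}$, we can at the same time make the preimage of $H_f$ in $Y$ irreducible.*

Indeed, $\pi=(x:y)$ is finite on the closure of $X$, because $\pi^*\mathcal O(1)$ is ample. The first claim follows because $G$ is primitive. The second follows from (I2), because the admissible $G$ have positive lower density.

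### Case (b)

Take $y$ from Proposition 4(a). The form $x=T_0^d$ has no zero on $X$, so Proposition 5 gives a form $G(x,y)$ with the required local properties.

Now suppose that $X_{\mathbb Q}$ is geometrically irreducible of dimension at least two. The section just found is geometrically a union of fibres of $t=y/x$, so we must modify it. We use the first step of Belyi's algorithm, applied over a function field as in Bogomolov–Pantev [BP].

**Lemma 6.** *Let $F$ be a field of characteristic zero and $\Omega\subset\bar F$ a finite set. There is a nonconstant $P\in F[u]$ such that $P(\Omega)$ and all critical values of $P$ lie in $F$.*

*Proof.* We may assume that $\Omega$ is Galois stable. Use induction on $j=\#(\Omega\setminus F)$. If $j=0$, take $P=u$. Otherwise put $b=\prod_{\alpha\in\Omega\setminus F}(u-\alpha)$. The union of $b(\Omega)$ with the critical values of $b$ is Galois stable and has at most $j-1$ elements outside $F$. If $P_1$ works for this set, take $P=P_1\circ b$. ∎

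By (C$_0$), the polynomial $t$ is nonconstant on $X_{\mathbb Q}$. Choose an affine coordinate $u$ that is algebraically independent of $t$ on $X_{\mathbb Q}$. Put $F=\mathbb Q(t)$, and let $X_F$ be the generic fibre of $t:X\to\operatorname{Spec}\mathbb Z[t]$.

Partition $X_F$ into smooth $F$-varieties. The function $u$ has a finite set $\Omega\subset\bar F$ of critical values on them. Take $P$ from Lemma 6, and let $s_1,\dots,s_r\in F$ list $P(\Omega)$ and the critical values of $P$. After multiplying $P$ by a nonzero element of $\mathbb Z[t]$, we may assume that $P\in\mathbb Z[t][u]$ and that all $s_i\in\mathbb Z[t]$. Put $w=P(t,u)$.

Outside the fibres $w=s_i$, the function $w$ is smooth on each part of $X_F$. Partition those fibres into smooth varieties too, and spread out. We obtain a nonzero $\mu\in\mathbb Z[t]$ such that, over $T=\operatorname{Spec}\mathbb Z[t,1/\mu]$, the scheme $X$ is a finite union of subschemes of two types:

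- (i) those on which $(t,w)$ is a smooth morphism to $\mathbb A^1_T$;
- (ii) those that are smooth over $T$ and on which $w=s_i(t)$ for some $i$.

Take $k$ large, with $k\ge\deg(\mu^2s_i)$ for all $i$. Take $M$ as in Proposition 5, larger than all primes in $\Sigma$. Let $c$ be a positive power of $M!$ that kills $\mathcal O(Z)$. Let $G_i\in\mathcal V_k$ be the homogenization of $c\mu^2s_i$; recall that $M$ does not depend on the $G_i$. For $G$ as in Proposition 5, put
$$f=g(t)+c\,\mu(t)^2w .$$

Then $f|_Z=\phi$. Let $\xi\in X\setminus Z$ be a closed point above $p$. We check that $f$ is good at $\xi$.

- If $p\le M$, then $f=g(t)$ on $X_p$. Use property (3).
- If $\mu(t)$ vanishes at $\xi$, then $f\equiv g(t)\pmod{\mathfrak m_\xi^2}$. Use property (2).
- Otherwise $c\mu^2$ is a unit at $\xi$, and $\xi$ lies on a subscheme of type (i) or (ii). In type (i), $f$ is the smooth pullback of a function whose derivative in $w$ is a unit. In type (ii), $f$ is the smooth pullback of $g+c\mu^2s_i$, which is good by property (4). In both cases (G) applies.

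Finally, the map $(t,t^2,\dots,t^k,c\mu^2w)$ on $X_{\mathbb Q}$ has two-dimensional image. By (I1), the scheme $X_{\mathbb Q}\cap\{f=0\}$ is geometrically irreducible for all $G$ outside a proper Zariski closed set. Such a set has density zero. Homogenizing $f$ completes the proof. ∎

## 7. Proofs of Theorems A and C

### Theorem A

For the induction, we prove the theorem under weaker hypotheses:

> $X$ is irreducible of dimension $m\ge2$ and dominates $\operatorname{Spec}\mathbb Z$. Its non-regular locus $E$ is a finite set of closed points disjoint from $S$.

If no $Y$ is given, take $Y=X_{\mathbb Q}$. The fibres of $X$ have dimension at most $m-1$. Define
$$Z=\coprod_{\xi\in S}\operatorname{Spec}(\mathcal O_{X,\xi}/\mathfrak m_\xi^2)\ \sqcup\ \coprod_{\xi\in E}\operatorname{Spec}(\mathcal O_{X,\xi}/\mathfrak m_\xi).$$
Let $\phi$ be a nonzero element of $\mathfrak m_\xi/\mathfrak m_\xi^2$ at each $\xi\in S$, and let $\phi=1$ on $E$. If $f|_Z=\phi$, then $X\cap H_f$ misses $E$, contains $S$, and is regular at the points of $S$.

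*The case $m=2$.* Apply Theorem B(a) and its supplement, and put $C=X\cap H_f$. At every closed point of $C$, the scheme $X$ is regular of dimension two and $f$ is good. So $C$ is regular of pure dimension one.

Since $C$ is quasi-finite over $\mathbb Z$, all its components are horizontal. The irreducible scheme $Y\times_XC$ surjects onto $C_{\mathbb Q}$. Hence $C$ is integral and flat over $\mathbb Z$.

*The case $m\ge3$.* Choose $f$ by Proposition 4(a). By (I1), applied through the Veronese embedding, we may also assume that the preimage $Y_1$ of $H_f$ in $Y$ is irreducible. Put $X_1=X\cap H_f$.

Every component of $X_1$ has dimension at least $m-1$. By (4.1), the fibres of $X_1$ have dimension at most $m-2$. So every component is horizontal and has dimension $m-1$. Since $Y_1\to(X_1)_{\mathbb Q}$ is finite and surjective, $X_1$ is irreducible.

The form $f$ is good at all but finitely many closed points. So the non-regular locus of $X_1$ is a finite set of closed points, and it is disjoint from $S$. Apply the induction hypothesis to $(X_1,S,Y_1)$. ∎

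### Theorem C

Let $S$ be the given set of points and $m=\dim X$. If $m=2$, then $X$ has finitely many non-regular points, and the case just proved applies.

Let $m\ge3$. Let $Q$ consist of the generic points of the non-regular locus $X_{\rm sing}$, together with the finitely many points in (GK2). No point of $Q$ is regular, so $Q\cap S=\emptyset$.

Choose $f$ by Proposition 4(a) so that it vanishes on $S$ and at no point of $Q$. This is possible for the following reasons.

- The requirements at closed points form a Taylor condition.
- For a non-closed point of $Q$ of characteristic $p$, add a smooth dense open subset of its closure to the stratification. The conditions (C$_i$) then prevent $f$ from vanishing at that point.
- A point of $Q$ of characteristic zero excludes only a proper linear subspace of forms.

By (I1), we may also assume that $D=X\cap H_f$ has irreducible generic fibre. As above, (4.1) then shows that $D$ is irreducible and horizontal of dimension $m-1$.

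The non-regular locus of $D$ lies in the union of $X_{\rm sing}\cap H_f$ with a finite set of closed points. Its dimension is therefore at most $m-3$, so $D$ satisfies $(R_1)$.

For $(S_2)$ we argue as in [GK, Theorem 3.4]. Let $\xi\in D$. Since $\xi\notin Q$, the ring $\mathcal O_{X,\xi}$ either is Cohen–Macaulay of dimension at most two or has depth at least three. Its quotient by the nonzerodivisor $f$ is then Cohen–Macaulay or has depth at least two.

By Serre's criterion, $D$ is normal. Being irreducible and horizontal, it is integral and flat over $\mathbb Z$. ∎
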